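\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bdry}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Taut foliations and Liouville fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A taut foliation of a closed $3$-manifold can be perturbed into a weakly
fillable contact structure. We prove that on a rational homology sphere the
perturbation can be made {\em Liouville} fillable, provided a single leaf is
not a plane or a cylinder. Without a condition on the leaves this is false.
The theorem holds on any closed $3$-manifold if an exact $2$-form is positive
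on the leaves, and the contact structures it produces receive a Liouville
cobordism from every closed contact $3$-manifold. In particular, the rational
homology spheres foliated by Hatcher and Roberts bound Liouville domains with
both orientations whenever the fiber has genus at least two.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{HKM2}, Honda, Kazez and Mati\'c set out to locate the gap between
tight and Stein fillable contact structures, and the place of symplectically
fillable structures within it. Their fillability theorem concerns a
pseudo-Anosov open book with connected binding and fractional Dehn twist
coefficient $c\geq 1$. They identified its contact structure with a
perturbation of a taut foliation of Hatcher \cite{Ha} and Roberts
\cite{Ro1,Ro2}, and then applied the theorem of Eliashberg and Thurston
\cite{ET}. This yields a {\em weak} filling. The present paper asks how much
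more a taut foliation gives.

The Eliashberg--Thurston filling of $Y$ is $[-1,1]\times Y$, with one end
closed off by a symplectic cap \cite{El,Et}. When an exact $2$-form is positive
on the leaves, $[-1,1]\times Y$ can be made into a Liouville domain with two
boundary components (see Massoni \cite{Ma}). By Stokes' theorem, however, a cap
is never exact. This loss is sometimes unavoidable. Building on Ghiggini
\cite{Gh}, Bowden \cite{B1} found boundary components of such domains which
have no Liouville filling, and Min \cite{Mi} has given many more strongly
fillable structures without Liouville fillings. We show that, for perturbations
of foliations, the loss is unavoidable only if every leaf is a plane or a
cylinder.

Foliations will be cooriented and of class $C^{1,0}$, so that $T\F$ is
continuous. As in \cite{Ma}, $\F$ is {\em hypertaut} if some smooth exact
$2$-form is positive on $T\F$. For $C^1$ foliations this means that there is no
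nonzero invariant transverse measure \cite{Su}. On a rational homology sphere,
every taut foliation is isotopic to a hypertaut one
\cite[Corollary~5.6 and Theorem~6.1]{CKR}. Call a closed connected contact
$3$-manifold {\em maximal} if every closed connected contact $3$-manifold
admits a Liouville cobordism to it. A maximal manifold is Liouville fillable,
and every $4$-dimensional Liouville domain with connected boundary embeds in
one of its Liouville fillings. Our main result is the following.

\begin{thm}\label{main}
Let $\F$ be a hypertaut foliation of a closed, connected, oriented
$3$-manifold $Y$. Suppose some leaf of $\F$ is neither a plane nor a cylinder.
Then every $C^0$-neighborhood of $T\F$ contains a positive contact structure
$\xi_+$ and a negative contact structure $\xi_-$ such that $(Y,\xi_+)$ and
$(-Y,\xi_-)$ are maximal. In particular, both are Liouville fillable.
\end{thm}

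\begin{cor}\label{qhs}
If a rational homology sphere carries a taut foliation with a leaf whose
fundamental group is nonabelian, then with either orientation it is the
boundary of a Liouville domain.
\end{cor}

\begin{proof}
Isotope the foliation to be hypertaut and apply Theorem~\ref{main}.
\end{proof}

The hypothesis on the leaves cannot be removed, as Bowden's examples show
(Section~\ref{smooth}). It is automatic for hypertaut $C^2$ foliations with a
leaf that is not dense. For $C^2$ foliations, moreover, the conclusion holds
for {\em all} sufficiently close contact structures.

We then return to the setting of \cite{HKM2}. Let $S$ be a compact oriented
surface with one boundary component, and let $N$ be the mapping torus of a
pseudo-Anosov map of $S$. In the coordinates of \cite[Theorem~4.2]{HKM2},
Roberts constructs a taut foliation of the filling $N(r)$ for all rational $r$
in $(-\infty,\infty)$, $(-\infty,1)$ or $(-1,\infty)$, according as the
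degeneracy slope is infinite, positive or negative. We call this {\em Roberts'
interval}. The manifolds of the open books with $c\geq 1$ are among these
fillings.

\begin{thm}\label{roberts}
Suppose that $S$ has genus at least two, that $r$ lies in Roberts' interval,
and that $N(r)$ is a rational homology sphere. Then $N(r)$ and $-N(r)$ both
carry maximal, hence Liouville fillable, contact structures.
\end{thm}

For example, let $K\subset S^3$ be a hyperbolic fibered knot of genus at least
two. If its fractional Dehn twist coefficient vanishes, as it does when $K$ is
amphichiral, then $S^3_r(K)$ bounds Liouville domains with both orientations
for {\em every} rational $r\neq 0$.

The idea of the proof of Theorem~\ref{main} is to absorb the second boundary
component instead of capping it. Fix a maximal contact manifold $M$, and an
open book $(P,\phi)$ for it. A leaf with nonabelian fundamental group can be
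blown up until it contains a copy of $P$. Cut $Y$ along $P$ and reglue by
$\phi^{-1}$. The result $Y'$ is still one end of a Liouville domain. Whatever
the other end is, it is cobordant to $M$. Summing $M$ into $Y'$ along $P$
restores the twist $\phi$, and leaves $Y$ as the only boundary component.

Section~\ref{regluing} sets up the regluing, which rests on Avdek's Liouville
connect sum \cite{Av}. Section~\ref{normal} puts the two contact approximations
in a common normal form along $P$. The manifold $M$ is a tool rather than our
goal, and Section~\ref{bundles} derives it from the uniqueness theorem of
\cite{HKM1}. (For maximality with respect to strong cobordisms, and the
corresponding question for Weinstein cobordisms, see \cite{La,CE}.) The
theorems are proved in Section~\ref{proofs}.

\section{Regluing along a transverse surface}\label{regluing}

\subsection{Preliminaries}

Manifolds are oriented and plane fields are cooriented. By a {\em flow} we mean
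a smooth oriented line field, and ``transverse to a flow'' always means
positively transverse. A nowhere vanishing closed $2$-form $\omega$ determines
the flow $\Phi=\ker\omega$, oriented so that $\omega$ is positive on exactly
the planes transverse to $\Phi$. We then say that $\omega$ {\em dominates}
these planes.

Liouville cobordisms can be composed along contactomorphic boundary components,
after rescaling and inserting pieces of symplectizations. We do this without
comment. We also use Giroux's theorem \cite{Gi} that every closed connected
contact $3$-manifold is supported by an open book with connected binding, whose
page may be taken to have positive genus. Finally, we need the following form
of the approximation theorem.

\begin{thm}[\cite{ET,B2,KR1}]\label{approx}
A cooriented $C^{1,0}$ foliation of a closed oriented $3$-manifold, other than
the foliation of $S^1\times S^2$ by spheres, is a $C^0$-limit of positive
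contact structures and also of negative contact structures.
\end{thm}

The next lemma is well known; compare \cite{ET,Ma}.

\begin{lemma}\label{pair}
Let $\xi_+$ and $\xi_-$ be a positive and a negative contact structure on a
closed $3$-manifold $Y$, both dominated by an exact form $\omega=d\lambda$.
Then $(Y,\xi_+)\sqcup(-Y,\xi_-)$ is the boundary of a Liouville domain
diffeomorphic to $[-1,1]\times Y$, up to the coorientation of $\xi_-$.
\end{lemma}

\begin{proof}
Write $\xi_\pm=\ker\alpha_\pm$ with $\alpha_\pm\wedge\omega>0$. Choose a smooth
function $a$ with $a(s)=0$ for $s\leq-\delta$, $a(s)=s$ for $s\geq\delta$, and
$a'(s)>0$ for $s>-\delta$. On $\R\times Y$ let
$\theta=\lambda+a(s)\alpha_+-a(-s)\alpha_-$. Then
$$d\theta\wedge d\theta=2\,ds\wedge\big(a'(s)\alpha_++a'(-s)\alpha_-\big)\wedge
\big(\omega+a(s)d\alpha_+-a(-s)d\alpha_-\big).$$
For $|s|\geq\delta$ this is positive by the contact conditions. For
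$|s|\leq\delta$ it is positive if $\delta$ is small. On $\{\pm T\}\times Y$ the
form $\theta$ restricts to $\lambda\pm T\alpha_\pm$. For large $T$ this is a
contact form, positive for the boundary orientation of $[-T,T]\times Y$, whose
kernel is isotopic to $\xi_\pm$ by Gray's theorem.
\end{proof}

\subsection{Regluing}\label{sub:reglue}

Let $P$ be a compact connected surface with nonempty boundary. Suppose
$P\times[-\eta,\eta]$ is embedded in $Y$ so that the second coordinate $t$ runs
along a flow $\Phi$. A family of contact structures $\xi_\eps$, defined for all
small $\eps>0$ and transverse to $\Phi$, is {\em standard along $P$} if
$$\xi_\eps=\ker(dt+\eps\beta)\quad\mbox{on }P\times[-\eta,\eta].$$
Here $\beta$ is a Liouville form on $P$ if the $\xi_\eps$ are positive, and
$-\beta$ is a Liouville form if they are negative.

Let $\phi$ be a diffeomorphism of $P$ which is the identity near $\bdry P$.
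Form $Y(\phi)$ by cutting $Y$ along $P\times\{0\}$ and gluing $(x,0^-)$ to
$(\phi(x),0^+)$. The flow descends to $Y(\phi)$. On $P\times[-\eta,0]$, replace
$dt+\eps\beta$ by
$$dt+\eps\big((1-\rho(t))\beta+\rho(t)\phi^*\beta\big),$$
where $\rho$ increases from $0$ to $1$ and is constant near both ends. For
small $\eps$ this defines a contact structure $\xi_\eps(\phi)$ on $Y(\phi)$. It
has the same sign as $\xi_\eps$ and is transverse to the flow.

The new family is standard along $P\times\{\eta/2\}$, and regluing there by
$\phi^{-1}$ returns $Y$. The resulting contact form is $dt+\eps\beta_t$, for a
loop of forms $\beta_t$ which equal $\beta$ near $\bdry P$ and for which
$d\beta_t$ has the sign of $d\beta$. A linear homotopy to the constant loop
shows that, for small $\eps$,
\begin{equation}\label{undo}
\xi_\eps(\phi)(\phi^{-1})\ \mbox{ is isotopic to }\ \xi_\eps.
\end{equation}

\begin{lemma}\label{sum}
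Let $\xi_\eps$ be positive and standard along $P$, and let $(Z,\zeta)$ be
supported by the open book $(P,\phi)$. For small $\eps$ there is a Liouville
cobordism from $(Y,\xi_\eps)\sqcup(Z,\zeta)$ to $(Y(\phi),\xi_\eps(\phi))$.
\end{lemma}

\begin{proof}
Avdek's theorem \cite{Av} says the following. Given two disjoint Liouville
embeddings of a Liouville domain as a hypersurface in a closed, possibly
disconnected, contact manifold, there is a Liouville cobordism from that
manifold to their Liouville connect sum. The sum is formed by deleting standard
neighborhoods of the two hypersurfaces and identifying the boundaries. We apply
this to $P\times\{0\}\subset Y$ and a page of $Z$.

The open book $(P,id)$ is the union of standard neighborhoods of two pages.
Summing with it along the first page therefore returns $(Y,\xi_\eps)$, with the
neighborhood of the second page taking the place of the neighborhood of $P$.
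By the Thurston--Winkelnkemper construction, $(Z,\zeta)$ is obtained from
$(P,id)$ by regluing along the second page by $\phi$. Hence the sum with $Z$ is
$(Y(\phi),\xi_\eps(\phi))$.
\end{proof}

Now suppose that $\Phi=\ker\omega$. On $P\times[-\eta,\eta]$ the form $\omega$
is the pullback of an area form $\sigma$ on $P$. If $\phi$ preserves $\sigma$,
then $\omega$ descends to $Y(\phi)$ and dominates $\xi_\eps(\phi)$. By Moser's
argument this can be arranged in every mapping class. We also need to preserve
exactness, which we do with Giroux's correction of the monodromy.

\begin{lemma}\label{exact}
If $\omega$ is exact, then every mapping class of $(P,\bdry P)$ has a
representative $\phi$ for which $\omega$ descends to an exact form on $Y(\phi)$.
\end{lemma}

\begin{proof}
Write $\omega=d\lambda$. After adding an exact form to $\lambda$, we may assume
that on $P\times[-\eta,\eta]$ it is the pullback of a form $\lambda_0$ on $P$.
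Let $\phi_1$ be an area-preserving representative. The form
$\nu=\phi_1^*\lambda_0-\lambda_0$ is closed and vanishes near $\bdry P$. Let
$\psi_1$ be the time-one flow of the vector field $X$ with $\iota_X\sigma=-\nu$,
and put $\phi=\phi_1\psi_1$. By Cartan's formula,
$\phi^*\lambda_0=\lambda_0+dk$ for a function $k$ which vanishes near
$\bdry P$. Replacing $\lambda$ by $\lambda_0+d(\rho k)$ on $P\times[-\eta,0]$
gives a primitive of $\omega$ on $Y(\phi)$.
\end{proof}

\section{A normal form along a leaf}\label{normal}

Let $\F$ be a foliation of $Y$ transverse to a flow $\Phi$. A {\em block of
genus $n$} is a smoothly embedded $\Sigma\times[0,1]\subset Y$, where $\Sigma$
has genus $n\geq1$ and one boundary component, each $\Sigma\times\{t\}$ lies in
a leaf, and $t$ runs along $\Phi$.

In $\Sigma$ fix a chain of simple closed curves $c_1,\dots,c_n$: consecutive
curves meet once, and the others are disjoint. Fix also disjoint simple closed
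curves $d_1,\dots,d_n$ such that $d_i$ meets $c_i$ once and misses the other
$c_j$. This is possible because a regular neighborhood of such a configuration
has genus $n$ and one boundary component. The $2n$ curves form a basis of
$H_1(\Sigma)$. Let $\Lambda=c_1\cup\dots\cup c_n$. A regular neighborhood of
$\Lambda$ is an annulus if $n=1$, and has genus $g$ and one boundary component
if $n=2g$.

\begin{prop}\label{normalform}
Suppose we are given finitely many disjoint blocks and a $C^0$-neighborhood
$\mathcal{U}$ of $T\F$. Then $\mathcal{U}$ contains a positive contact
structure $\xi_+$ and a negative contact structure $\xi_-$, and in each block
there is a regular neighborhood $P$ of $\Lambda$, with the following property.
Each of $\xi_\pm$ is isotopic to the members of a family $\xi_{\pm,\eps}$ which
is transverse to $\Phi$ and is standard along every $P\times\{1/2\}$.
\end{prop}

\begin{proof}
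All modifications take place inside the blocks, so we describe them in one
block and for one sign. A plane field transverse to $\Phi$ is a connection on
$\Sigma\times[0,1]\to\Sigma$, and so defines a partial parallel transport along
paths in $\Sigma$. A {\em fiber coordinate} is a smooth function on part of the
block which has positive derivative along $\Phi$.

We will use holonomy along the $d_i$ to cancel the holonomy along the $c_i$,
and then flatten the contact structure near $\Lambda$. The use of attracting
holonomy to absorb an error follows \cite{ET,B2,KR1}.

\step{Step 1: Inserting holonomy.}
Choose a closed $1$-form $u$, supported in the interior of $\Sigma$ and
vanishing near $\Lambda$, with $\int_{d_i}u=1$ for all $i$. Choose a function
$v$, supported in $(0,1)$, which is positive on $(\frac14,\frac34)$ and
negative on $[\frac18,\frac14)\cup(\frac34,\frac78]$. Replace $\F$ in the block
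by
$$\F_\kappa=\ker\big(dt-\kappa\, v(t)\,u\big),$$
with $\kappa>0$ so small that $T\F_\kappa$ lies in the interior of
$\mathcal{U}$. This is a foliation. Its transport along paths in $\Lambda$ is
the identity, and its holonomy $h$ around each $d_i$ is the time-$\kappa$ flow
of $v\,\bdry_t$. Fix a closed interval $J$, centered at $\frac12$, such that
$h(J)$ lies above $J$. Let $J'$ be its middle third.

By Theorem~\ref{approx} there is a contact structure $\xi\in\mathcal{U}$ of the
desired sign, as close to $T\F_\kappa$ as we like. Since $\F_\kappa$ is smooth
in the block, transport for $\xi$ along any fixed compact family of paths is
then uniformly close to transport for $\F_\kappa$. We take $\xi$ close enough
for the statements in Step~2 to hold.

\step{Step 2: Closing up the lifts of $\Lambda$.}
Choose disjoint annular neighborhoods $A_i=\R/\Z\times[-1,1]$ of the $d_i$,
with coordinates $(x,y)$, such that $d_i=\{y=0\}$ and
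$\Lambda\cap A_i=\{x=0\}$. Over $A_i$, let $z$ be the fiber coordinate which
equals $t$ over $d_i$ and is constant along horizontal lifts of the $y$-lines.
For $z\in[\frac18,\frac78]$ we have
$$\xi=\ker\big(dz-f(x,y,z)\,dx\big).$$
The contact condition is $\bdry_yf\neq0$. After reversing $y$ if necessary, we
may assume $\bdry_yf>0$. We regard $f^y=f(\cdot,y,\cdot)$ as the slope of a
line field on the annulus $\R/\Z\times[\frac18,\frac78]$.

Let $H$ be the return map of $f^0$ on $\{x=0\}$. It is close to $h$, so $H(J)$
lies above $J$, $H(\frac3{16})<\frac3{16}$ and $H(\frac{13}{16})<\frac{13}{16}$.
The intervals $H^k(J)$, $k\in\Z$, are therefore defined, are pairwise disjoint,
and lie in $(\frac3{16},\frac{13}{16})$. For $\tau\in J$ let
$x\mapsto\ell(x,\tau)$, $x\in\R$, be the integral curve of $f^0$ with
$\ell(0,\tau)=\tau$. These curves sweep out an injectively immersed spiral
strip whose width tends to zero as $|x|\to\infty$.

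Let $g$ be any diffeomorphism of $J$ which is the identity near $\bdry J$. Let
$\chi:\R\to[0,1]$ equal $1$ on $[-m,m]$ and vanish outside $[-m-1,m+1]$, with
$|\chi'|\leq2$. Define a fiber-preserving diffeomorphism $G$ of the annulus,
supported in the strip, by
$$G\big(x,\ell(x,\tau)\big)=\big(x,\ (1-\chi(x))\,\ell(x,\tau)
+\chi(x)\,\ell(x,g(\tau))\big).$$
It preserves the line field $f^0$ except where $m\leq|x|\leq m+1$. If the strip
has width at most $\delta$ there, then $|G_*f^0-f^0|$ is at most $2\delta$ plus
the oscillation of $f^0$ on vertical segments of length $\delta$. For large $m$
we thus have $G_*f^0<f^{1/2}$. Since $G$ preserves the order of slopes,
$$f^{-1/2}<f^0<G^{-1}_*f^{1/2}.$$
Hence there is a function $\tilde f$ with $\bdry_y\tilde f>0$ such that
$\tilde f^y=f^y$ for $y\leq-\frac12$, $\tilde f^y=G^{-1}_*f^y$ for
$y\geq\frac12$, and $\tilde f=f$ for $z$ near $\frac18$ and $\frac78$. (These
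conditions are convex, so local solutions can be patched by a partition of
unity in $(x,z)$.)

Let $\Gamma$ be the fiber-preserving diffeomorphism which on the annulus at $y$
is $(1-\rho(y))\,id+\rho(y)\,G^{-1}$, where $\rho:[-1,1]\to[0,1]$ is $0$ for
$y\leq-\frac12$ and $1$ for $y\geq\frac12$. The contact structure
$\Gamma^*\ker(dz-\tilde f\,dx)$ is transverse to $\Phi$ and agrees with $\xi$
near the boundary of the region under consideration. Its transport along
$\{x=0\}$, from $y=-1$ to $y=1$, is $g$ on $J$ rather than the identity. The
estimate on $G$ is uniform in $g$, so the construction can be carried out
continuously for the family $(1-s)\,id+sg$. The new structure is therefore
isotopic to $\xi$.

The holonomy $H_i$ of $\xi$ around $c_i$, in the direction of increasing $y$,
is close to the identity. So $H_i(J')$ lies in the interior of $J$, and we can
choose $g$ over $A_i$ to equal $H_i^{-1}$ on $H_i(J')$. Do this for every $i$,
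and call the result $\xi'$. Its holonomy around $c_i$ is the identity on $J'$.
Removing the arcs $\Lambda\cap A_i$ from $\Lambda$ leaves a tree, along which
transport is unchanged and is close to the identity. Consequently there is a
fiber coordinate $w$ over $\Lambda$, with values in a closed interval $J_0$,
all of whose level sets are Legendrian lifts of $\Lambda$.

\step{Step 3: Flattening.}
Choose thin annular neighborhoods $N_i=\R/\Z\times[-1,1]$ of the $c_i$, again
with coordinates $(x,y)$ and with $c_i=\{y=0\}$. We take them to be plumbed in
the standard way: $N_i\cap N_j$ is empty if $|i-j|\geq2$, and is a square in
which the $x$-lines of each annulus are the $y$-lines of the other if
$|i-j|=1$. Put $N_i'=\{|y|\leq\frac12\}$.

For $i$ odd, extend $w$ over $N_i$ so that it is constant along horizontal
lifts of the $y$-lines. Then $\xi'=\ker(dw-f\,dx)$, where $f(x,0,w)=0$ and
$\bdry_yf\neq0$. Fix a closed interval $J_1$ in the interior of $J_0$. Let
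$\mu(y,w)\in[0,1]$ be smooth, nondecreasing in $|y|$, equal to $1$ near the
boundary of $[-1,1]\times J_0$, and zero exactly on
$[-\frac12,\frac12]\times J_1$. Replace $f$ by $\mu f$. In
$$\bdry_y(\mu f)=\mu\,\bdry_yf+f\,\bdry_y\mu$$
the two terms never have opposite signs. The new plane field is therefore
contact off
$$K_1=\bigcup_{i\ \rm odd}N_i'\times J_1,$$
and on $K_1$ it is tangent to the level sets of $w$. Transport along $\Lambda$
has not changed at heights in $J_0$.

Repeat this over the $N_j$ with $j$ even, starting from the new plane field.
We use the fiber coordinate $w'$ obtained by extending $w|_{c_j}$ along the
$y$-lines of $N_j$, and an interval $J_2\subset J_1$. On the part of $K_1$ over
$N_j$ we have $w'=w$ and $f\equiv0$, so nothing changes there. The result is a
confoliation $\xi''$ which is contact off
$$K=K_1\cup K_2,\qquad K_2=\bigcup_{j\ \rm even}N_j'\times J_2.$$
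Interpolating between $w$ and $w'$ by a cutoff function on $\Sigma$, we obtain
a fiber coordinate near $K$ which equals $w$ on $K_1$ and $w'$ on $K_2$. We
denote it again by $w$. Then $\xi''=\ker dw$ on $K$.

Using $(1-s)+s\mu$ in place of $\mu$, first for the odd annuli and then for the
even ones, gives a path of confoliations $\ker\alpha_s$, $s\in[0,1]$, from
$\xi'$ to $\xi''$. Normalize $\alpha_s$ near $K$ to agree with $dw$ on the
fibers. The set where $\alpha_s$ fails to be contact is $\emptyset$, $K_1$ or
$K$. On this set $\alpha_s=dw$, and also $d\alpha_s=0$ because the set is the
closure of its interior.

\step{Step 4: Perturbing.}
Let $P$ be a regular neighborhood of $\Lambda$ in the interior of
$\bigcup N_i'$. The annuli $N_i$, and hence $P$, can be taken to be the same
for both signs of $\xi$. Choose a Liouville form on a surface slightly larger
than $\bigcup N_i'$ which restricts to a Liouville form on $P$. Let $\beta$ be
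this form or its negative, according to the sign of $\xi$, and let $\gamma$ be
a $1$-form on $Y$ which agrees with the pullback of $\beta$ near $K$.

The coefficient of $\eps$ in
$(\alpha_s+\eps\gamma)\wedge d(\alpha_s+\eps\gamma)$ is
$\alpha_s\wedge d\gamma+\gamma\wedge d\alpha_s$. Where $\alpha_s$ is not
contact, it equals $dw\wedge d\beta$, which has the sign of $\xi$. By
compactness, $\alpha_s+\eps\gamma$ is contact for all $s\in[0,1]$ and all small
$\eps>0$. Hence $\ker(\alpha_1+\eps\gamma)$ is isotopic to $\xi'$, and so to
$\xi$. It is transverse to $\Phi$, and equals $\ker(dw+\eps\beta)$ on
$P\times J_2$. Finally, a fiber-preserving isotopy of the block, independent of
$\eps$, carries a translate of $w$ to $t$ near $P\times\{1/2\}$.
\end{proof}

\section{Surface bundles}\label{bundles}

Fix a closed hyperbolic $3$-manifold $M$ which fibers over the circle and has
$b_1(M)\geq2$, for instance the mapping torus of a pseudo-Anosov element of the
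Torelli group. Fix also a fibered face of its Thurston norm ball. By \cite{Th},
the fibrations over this face have connected fibers of unbounded genus, and
they all have the same Euler class. We use the following result.

\begin{thm}[Honda--Kazez--Mati\'c \cite{HKM1}]\label{unique}
A closed hyperbolic $3$-manifold which fibers over the circle with fiber $R$
carries, up to isotopy, exactly one positive tight contact structure $\xi$ with
$\langle e(\xi),R\rangle=\chi(R)$. Every positive contact structure
sufficiently close to the fibration is isotopic to it.
\end{thm}

Since the Euler classes agree, all fibrations over our face determine the same
contact structure, which we call $\xi_M$. It can be recognized as follows.

\begin{lemma}\label{recognize}
If a closed $2$-form dominates both a positive contact structure $\xi$ on $M$
and one of these fibrations, then $\xi$ is isotopic to $\xi_M$.
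\end{lemma}

\begin{proof}
The form also dominates a negative approximation of the fibration. Hence $\xi$
is weakly semi-fillable, and therefore tight \cite{ET}. Since $\xi$ and the
fibration are transverse to a common flow, they have the same Euler class.
\end{proof}

\begin{prop}\label{absorb}
For every closed connected contact $3$-manifold $(Z,\zeta)$ there is a
Liouville cobordism from $(Z,\zeta)\sqcup(M,\xi_M)$ to $(M,\xi_M)$.
\end{prop}

\begin{proof}
Let $(Z,\zeta)$ be supported by an open book $(P,\phi)$ of genus $g\geq1$ with
connected binding. Choose a fibration over our face whose fiber $R$ has genus
at least $2g$. Represent its monodromy by an area-preserving map $f$. The area
form gives a closed $2$-form $\omega$ on $M$, whose kernel is the suspension
flow $\Phi$.

Choose a block of genus $2g$, and identify $P$ with a neighborhood of its
chain. Extend $\phi$ over $R$ by the identity. As $R$ is closed, each of its
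mapping classes is a product of positive Dehn twists about nonseparating
curves. Write $\phi^{-1}\simeq\tau_k\cdots\tau_1$ in this way. At successively
higher levels of the fibration, above the first block, choose $k$ blocks of
genus one such that the curve $c_1$ of the $j$th block is the curve of $\tau_j$.

Proposition~\ref{normalform} gives a positive family $\xi_\eps$, transverse to
$\Phi$, which is standard along $P$ and along $k$ annuli. By
Lemma~\ref{recognize}, $\xi_\eps$ is isotopic to $\xi_M$. Reglue along these
surfaces by area-preserving representatives of $\phi,\tau_1,\dots,\tau_k$. The
new manifold is an $R$-bundle with monodromy
$f\tau_k\cdots\tau_1\phi\simeq f$, so it is $M$ again. The form $\omega$
descends to it, and dominates both the fibers and the reglued contact
structure. That structure is therefore $\xi_M$.

An annulus with a positive Dehn twist is an open book for the standard $S^3$.
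Thus Lemma~\ref{sum}, applied $k+1$ times, gives a Liouville cobordism to
$(M,\xi_M)$ from the disjoint union of $(M,\xi_M)$, $(Z,\zeta)$ and $k$
standard spheres. Fill the spheres with balls.
\end{proof}

To use this, we must fill the incoming copy of $M$.

\begin{lemma}\label{hypertautM}
$M$ carries a smooth hypertaut foliation which is transverse to a suspension
flow of one of our fibrations.
\end{lemma}

\begin{proof}
Write $M=R\times\R/(x,t+1)\sim(f(x),t)$. Consider the graph of nonseparating
curves on $R$, in which two curves are joined if they are disjoint and their
union does not separate. It is connected, since $R$ has genus at least two
\cite{Hr}. After an isotopy of $f$, we may therefore choose a path
$a_0,\dots,a_m$ in this graph with $m\geq2$ and $f(a_m)=a_0$, and assume that
$f$ fixes a point $x_0$ lying on none of the $a_j$.

For $0\leq j<m$, let $u_j$ be the differential of a monotone step function
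across a thin annulus about $a_j$, with total step $1$. Extend to all $j\in\Z$
by $u_{j+m}=f^*u_j$. The supports of $u_j$ and $u_{j+1}$ are disjoint. Let
$v\geq0$ be a smooth function which is positive exactly on
$(-\frac23,\frac23)$, and put $v_j(t)=v(mt-j)$. The form
$$dt-\sum_jv_j(t)\,u_j$$
descends to $M$. It is integrable, because $v_i$ and $v_j$ have disjoint
supports for $|i-j|\geq2$. It defines a foliation $\mathcal{G}$ transverse to
$\bdry_t$, and each leaf in $R\times\R$ meets $\{x_0\}\times\R$.

The intervals $I_j=[\frac{j-1/3}{m},\frac{j+2/3}{m})$ partition $\R$, and only
$v_j$ and $v_{j+1}$ are nonzero on $I_j$. Take a loop at $x_0$ which misses the
support of $u_{j+1}$ and crosses that of $u_j$ once, in the positive direction.
On $I_j$ its holonomy is the time-one flow of $v_j\bdry_t$. This maps $I_j$
into itself and moves every point upward. So each point of $I_j$ lies in a
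half-open subinterval with infinitely many disjoint images in $I_j$, and any
invariant transverse measure vanishes on $I_j$. Hence $\mathcal{G}$ has no
nonzero invariant transverse measure, and it is hypertaut by \cite{Su}.
\end{proof}

\begin{cor}\label{Mmax}
$(M,\xi_M)$ is maximal.
\end{cor}

\begin{proof}
Apply Theorem~\ref{approx} and Lemma~\ref{pair} to the foliation of
Lemma~\ref{hypertautM}. We get a Liouville domain with boundary
$(M,\xi)\sqcup(Z,\zeta)$, where $\xi$ is transverse to the suspension flow.
Then $\xi$ is tight and has the Euler class of the fibration, so it is $\xi_M$
by Theorem~\ref{unique}. Attaching the cobordism of Proposition~\ref{absorb}
gives a Liouville filling of $(M,\xi_M)$. Now apply Proposition~\ref{absorb} to
an arbitrary contact manifold, and close off the incoming copy of $M$ with this
filling.
\end{proof}

\section{Liouville fillability}\label{proofs}

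\subsection{Creating genus in a leaf}

We use three results of Kazez and Roberts \cite{KR2} about a $C^{1,0}$
foliation transverse to a flow $\Phi$. Each modifies the foliation by an
arbitrarily $C^0$-small amount.
\begin{enumerate}
\item The leaves can be made smooth by an isotopy.
\item A leaf $L$ can be blown up to a region $L\times[0,1]$, carrying any
prescribed foliation transverse to the intervals and tangent to the boundary.
This is the Denjoy blowup of Dippolito; see \cite[Corollary~7.5]{KR2} and
\cite[Lemma~2.15]{B2}.
\item A compact product region, foliated as a product and with intervals along
$\Phi$, can be made smooth in its interior by an isotopy.
\end{enumerate}

\begin{lemma}\label{genus}
Let $\F$ be transverse to $\Phi$, and suppose that it has a noncompact leaf $L$
which is neither a plane nor a cylinder. Then, for every $n$, there are
foliations arbitrarily $C^0$-close to $\F$ which contain a block of genus $n$.
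\end{lemma}

\begin{proof}
Given a surjection $u:\pi_1(L)\to\Z$, compose it with the action on $[0,1]$ of
a diffeomorphism without interior fixed points. Blow up $L$ and insert the
suspension of this representation. The inserted interior leaves are copies of
the infinite cyclic cover $L_u$, and they have no holonomy.

If $L$ has at most two ends, it has positive genus. Taking $u$ to be
intersection with a nonseparating closed curve, we obtain a leaf with
infinitely many ends. So we may assume that $L$ has at least three ends.

Then $L$ contains a pair of pants $Q$ whose complement has three noncompact
components. Choose properly embedded lines from the first and from the second
of these components to the third, meeting $Q$ in two disjoint arcs. Let $u$ be
intersection with the two lines, oriented so that $u$ takes the values
$1,1,-2$ on the components of $\bdry Q$. The arcs cut $Q$ into a disk. In
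$L_u$, the union of $k$ consecutive lifts of this disk is a connected surface
of Euler characteristic $2-k$. No boundary component of $Q$ has a closed lift,
so each boundary component of this surface contains one of the four unglued
arcs. Its genus is thus at least $(k-4)/2$.

Hence a leaf without holonomy contains a compact subsurface of genus $n$ with
one boundary component. By Reeb stability, a slightly larger subsurface has a
neighborhood which is foliated as a product, with intervals along $\Phi$.
Smoothing this neighborhood produces the block.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

It suffices to find $\xi_+$, since the hypotheses also hold on $-Y$. Let
$\omega$ be an exact form dominating $\F$, and let $\Phi=\ker\omega$. By
Stokes' theorem, $\F$ has no compact leaf.

Fix an open book $(P,\phi)$ for $(M,\xi_M)$, of genus $g\geq1$ and with
connected binding. By Lemma~\ref{genus}, we may replace $\F$ by an arbitrarily
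close foliation, still transverse to $\Phi$, which contains a block of genus
$2g$. Proposition~\ref{normalform} gives a positive contact structure $\xi_+$
in the prescribed neighborhood of $T\F$. It also gives a positive family
$\xi_{+,\eps}$ and a negative family $\xi_{-,\eps}$, both transverse to $\Phi$
and standard along the same copy of $P$, with $\xi_{+,\eps}$ isotopic to
$\xi_+$.

By Lemma~\ref{exact}, the mapping class of $\phi^{-1}$ has a representative
$\psi$ for which $\omega$ descends to an exact form on $Y'=Y(\psi)$. Having
fixed $\psi$, take $\eps$ small. The contact structures
$\xi'_\pm=\xi_{\pm,\eps}(\psi)$ are then defined, and the exact form dominates
both. By Lemma~\ref{pair} there is a Liouville domain $W$ with
$$\bdry W=(Y',\xi'_+)\sqcup(Z,\zeta),$$
where $Z=-Y'$.

Let $(Z_0,\zeta_0)$ be any closed connected contact $3$-manifold. Omitting the
contact structures from the notation, we compose the following Liouville
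cobordisms:
$$Z_0\ \longrightarrow\ Y'\sqcup Z\sqcup Z_0\ \longrightarrow\
Y'\sqcup Z\sqcup M\ \longrightarrow\ Y'\sqcup M\ \longrightarrow\ Y'(\psi^{-1}).$$
The first is the disjoint union of $W$ with a trivial cobordism. The second is
given by Corollary~\ref{Mmax}, and the third by Proposition~\ref{absorb}. The
fourth is Lemma~\ref{sum} for the open book $(P,\psi^{-1})$ of $(M,\xi_M)$. By
(\ref{undo}), the final contact manifold is $(Y,\xi_+)$. Therefore $(Y,\xi_+)$
is maximal. Taking $Z_0=S^3$ and filling it with a ball gives a Liouville
filling. \qed

\subsection{The Hatcher--Roberts foliations}

\begin{proof}[Proof of Theorem~\ref{roberts}]
We recall the form of Roberts' construction \cite{Ro1,Ro2}; it is summarized in
the proof of \cite[Lemma~4.4]{HKM2}. Finitely many copies of the fiber $S$ cut
$N$ into slabs. Each slab contains one product disk $\alpha_i\times I$, where
$\alpha_i$ is a properly embedded arc of $S$. The fibers and disks are smoothed
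into a branched surface, whose complementary regions are the products
$S_i\times I$. Here $S_i$ is $S$ cut along $\alpha_i$. The foliation is
obtained from a lamination fully carried by this branched surface, by foliating
the complementary regions as products and capping off with meridian disks.

It follows that some leaf contains a copy of $S_i$. Since $S$ has genus at
least two, $S_i$ contains a one-holed torus, so this leaf is neither a plane
nor a cylinder. As $N(r)$ is a rational homology sphere, the foliation is
isotopic to a hypertaut one, and Theorem~\ref{main} applies.
\end{proof}

For a hyperbolic fibered knot in $S^3$ with fractional Dehn twist coefficient
zero, the degeneracy slope is the meridian. Roberts' interval is then
$(-\infty,\infty)$ in the usual coordinates, which gives the example in the
introduction.

\subsection{Smooth foliations and an example}\label{smooth}

Let $\F$ be a $C^2$ foliation without closed leaves, whose leaves are not all
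planes and not all cylinders. Vogel \cite{Vo} proved that all positive contact
structures sufficiently close to $\F$ are isotopic. We write $\xi_\F$ for their
isotopy class.

\begin{cor}
Let $\F$ be a $C^2$ foliation of a closed, connected, oriented $3$-manifold,
with no nonzero invariant transverse measure. Then at least one of the
following holds:
\begin{enumerate}
\item every leaf of $\F$ is a dense plane or a dense cylinder;
\item all positive contact structures sufficiently close to $\F$ are maximal.
\end{enumerate}
\end{cor}

\begin{proof}
The foliation is hypertaut and has no closed leaf. If some leaf is not dense,
there is an exceptional minimal set. By Duminy's theorem \cite{CC}, this set
contains a leaf with a Cantor set of ends. So if (1) fails, some leaf is
neither a plane nor a cylinder, and (2) follows from Theorem~\ref{main} and
Vogel's theorem.
\end{proof}

Read backwards, the corollary turns a symplectic obstruction into a dynamical
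one. If $\xi_\F$ has no Liouville filling, or if the second Betti numbers of
its Liouville fillings are bounded, then $\F$ is a minimal foliation by planes
and cylinders.

\medskip\noindent{\bf Example.}
The homology sphere $Y=-\Sigma(2,3,17)$ is a quotient of
$\widetilde{SL}(2,\R)$. The weak stable foliation $\F$ of its algebraic Anosov
flow is smooth and hypertaut, and its leaves are planes and cylinders. The
left-invariant positive contact structures on $Y$ form a connected family. This
family has $T\F$ in its closure, and it contains a structure tangent to the
Seifert fibers. Hence $\xi_\F$ is the tangential structure, which has no
Liouville filling by Ghiggini \cite{Gh} and Bowden \cite[Section~4]{B1}. So
Theorem~\ref{main} fails without the hypothesis on the leaves.

\subsection{Questions}

The theorem is silent about a foliation by planes and cylinders, unless the
foliation is a limit of foliations with more complicated leaves. The example
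above suggests where the true boundary lies.

\begin{q}
Suppose a minimal hypertaut foliation is not topologically equivalent to a weak
foliation of an Anosov flow. Is it a $C^0$-limit of Liouville fillable contact
structures?
\end{q}

Our fillings contain the domain of Lemma~\ref{pair}, which has disconnected
boundary and so is not Weinstein. The proof therefore does not produce Stein
fillings.

\begin{q}
Which of the contact structures of Theorem~\ref{main} are Stein fillable, that
is, supported by an open book whose monodromy is a product of positive Dehn
twists?
\end{q}

\end{document}
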